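\documentclass[a4paper,oneside,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\rr}{\mathbb R}
\newcommand{\DD}{\mathbb D_+}
\newcommand{\p}{\partial}
\newcommand{\ii}{\mathrm i}
\newcommand{\e}{\mathrm e}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cY}{\mathcal Y}
\newcommand{\dN}{\dot{\mathcal N}}
\newcommand{\Hc}{H_{\rm c}}
\newcommand{\Hl}{H_{\rm loc}}
\newcommand{\Cc}{C^\infty_{\rm c}}
\newcommand{\WF}{\mathrm{WF}}
\newcommand{\WFb}{\mathrm{WF}_{\rm b}}
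\newcommand{\Psb}{\Psi_{\rm b}}
\newcommand{\HH}{{\rm HH}}
\newcommand{\PE}{P_{\rm E}}
\newcommand{\gE}{\gamma_{\rm E}}
\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{The Hartle--Hawking state on rotating Anti-de Sitter black holes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider Klein--Gordon fields on two-sided, non-extremal Kerr--AdS black holes, with Dirichlet boundary conditions and any mass above the Breitenlohner--Freedman bound. We prove that there are two-point functions which satisfy the holographic Hadamard condition and are thermal for the horizon Killing field if and only if the Hawking--Reall bound $r_+^2>|a|$ holds. In that case they define a pure state at the Hawking temperature, and they are the only invariant holographic Hadamard two-point functions on the whole spacetime. All other holographic Hadamard two-point functions converge to them at late times in the exterior, up to the conformal boundary. Existence, uniqueness and convergence are proved for a class of analytic black holes in any dimension $n\geq3$.
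\end{abstract}

\maketitle

\section{Introduction and summary of results}

\subsection{Introduction}

Hartle and Hawking \cite{HH} and Israel \cite{Is} proposed that a black hole can be in equilibrium with a quantum field. The equilibrium state should be invariant under the Killing flow that generates the horizon, thermal in the exterior, and Hadamard everywhere, including at the horizon. For Kerr black holes this fails, because the generator of the horizon is spacelike far from the hole \cite{KW}.

Hawking and Reall \cite{HR} observed that a negative cosmological constant can remove this obstruction. On Kerr--AdS with unit AdS radius, the generator is timelike from the horizon to the conformal boundary precisely when $r_+^2>|a|$. The equilibrium state is then expected to exist. It is the bulk counterpart of the thermofield double state in the AdS/CFT correspondence \cite{Ma}.

In this paper we prove that the state exists, that it is unique, that it attracts all other admissible states, and that the Hawking--Reall bound is the exact threshold.

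\subsection*{Classical fields}
Well-posedness and propagation of singularities on asymptotically AdS spacetimes are due, in the form used here, to Vasy \cite{Va}. Under the Hawking--Reall bound, Holzegel and Warnick \cite{HW} proved positivity of the energy and boundedness of solutions on Kerr--AdS. Holzegel and Smulevici \cite{HS} proved logarithmic decay. Beyond the bound, Dold \cite{Do} constructed growing modes.

\subsection*{Quantum fields}
On globally hyperbolic spacetimes, Kay \cite{Ka85} constructed thermal states on the union of the two exteriors. Kay and Wald \cite{KW} proved that an invariant Hadamard state is unique and thermal on a subalgebra attached to the horizon; see also \cite{Ka93} and \cite[App.~B]{KL}. The existence of a Hadamard state across the horizon was proved by Sanders \cite{Sa} for static horizons and by G\'erard \cite{Ge} for stationary ones. These are the results closest to ours. Both assume global hyperbolicity and a positive mass term. Neither gives uniqueness among all invariant Hadamard states on the full algebra, or convergence at late times.

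For AdS black holes, the BTZ case can be treated by the method of images \cite{St}, and a formal construction in corotating coordinates is discussed in \cite{Kr}. Monteverdi and Winstanley \cite{MW} conjectured that the state exists on five-dimensional Myers--Perry--AdS black holes with equal angular momenta and no speed-of-light surface, and studied it by mode sums. The general existence theorems for Hadamard states in the presence of a boundary \cite{Wr,GaW,CS} use deformation arguments, which do not preserve symmetries. We know of no earlier proof of existence on Kerr--AdS.

\subsection{Setup}
Let $(X,g)$ be the Kruskal extension of the black hole with its conformal boundary attached. We write $X^\pm$ for the two exteriors and $\cB$ for the bifurcation surface. The horizon Killing field is $K$, its flow is $\phi_t$, its surface gravity is $\kappa$, and $\beta=2\pi/\kappa$. The field equation is
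\[
Pu=0,\qquad P=\Box_g+m^2,\qquad m^2=\nu^2-\tfrac{(n-1)^2}{4},\quad \nu>0,
\]
with Dirichlet boundary conditions.

The admissible two-point functions $\Lambda^\pm$ are those satisfying the \emph{holographic Hadamard condition} of Wrochna \cite{Wr},
\begin{equation}\label{had}
\WFb'(\Lambda^\pm)\subset\dN^\pm\times\dN^\pm .
\end{equation}
Here $\WFb'$ is an operator wave front set defined with Melrose's b-calculus, and $\dN^\pm$ are the two halves of the compressed characteristic set. In the interior, \eqref{had} is the usual Hadamard condition. At the boundary it prescribes conormal regularity. Precise definitions are in Section \ref{s2}.

\subsection{Main results}

\begin{theorem}[See Thms.~\ref{exist}, \ref{unique}, \ref{nogo} \& Prop.~\ref{kerr}]\label{main1}
Let $(X,g)$ be a non-extremal Kerr--AdS black hole with $|a|<1$, and let $\nu>0$.
\begin{enumerate}
\item If $r_+^2>|a|$, there is exactly one $K$-invariant pair $\Lambda^\pm_\HH$ of holographic Hadamard two-point functions on $X$. It defines a pure state, and it is $\beta$-KMS on $X^+$.
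\item If $r_+^2\leq|a|$, no holographic Hadamard two-point functions on $X^+$ are KMS for $K$, at any positive temperature.
\end{enumerate}
\end{theorem}

Part (1) does not assume that the state is thermal. In part (2), the case $r_+^2<|a|$ follows from a known argument \cite{KW}, cf.~\cite{PSV}, and the new case is equality. There $K$ is timelike throughout the interior of $X^+$, and the obstruction is located at the conformal boundary.

\begin{theorem}[See Thm.~\ref{therm}]\label{main2}
Suppose $r_+^2>|a|$. Let $\Lambda^\pm$ be holographic Hadamard two-point functions defined near the late part of the closure of $X^+$. Then, with $f_t=f\circ\phi_{-t}$,
\[
\lim_{t\to+\infty}\big(f_t\,\big|\,(\Lambda^\pm-\Lambda^\pm_\HH)f'_t\big)=0
\]
for all $f,f'\in\Hc^{-1,-\infty}(X^+)$.
\end{theorem}

The test space in Theorem \ref{main2} contains distributions, and their supports may meet the boundary. Hence the Wick square, the renormalized stress-energy tensor and the two-point function of the boundary theory all approach their equilibrium values. Theorems \ref{main1}(1) and \ref{main2} hold for every black hole in a class which includes those of \cite{MW}; see Subsection \ref{MP}.

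The idea we take from \cite{Wr} is that \eqref{had} propagates along broken bicharacteristics and determines $\Lambda^\pm$ modulo terms that are regular \emph{up to the boundary}. Propagation reduces the existence problem to one Cauchy surface. Away from $\cB$ we use that thermal states have positive frequency, as in \cite{SV}. At $\cB$ we use Wick rotation, as in \cite{Sa,Ge}, but only locally, so that no Euclidean Green's function is needed.

Regularity up to the boundary implies that the difference of two states is made of solutions of finite energy. We prove that the generator of the exterior dynamics has absolutely continuous spectrum, so these solutions disperse. This gives both uniqueness and convergence. The use of Holmgren's theorem at a bifurcate horizon goes back to \cite{KW}. Late-time limits have been deduced from the Hadamard condition and classical decay in \cite{FH,HWZ}, on spacetimes without boundary.

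\subsection{Outlook}
We obtain no rate in Theorem \ref{main2}. For $r_+^2\le|a|$ we do not study invariant states that are not KMS. We also do not treat Neumann or Robin conditions, for which the energy need not be positive \cite{HW}.

\subsection{Plan of the paper}
Section \ref{s2} introduces the black holes and states the results quoted from \cite{Va,Wr}. Section \ref{s3} studies the classical dynamics in the exterior. Section \ref{s4} constructs $\Lambda^\pm_\HH$, and Section \ref{s5} proves uniqueness and convergence. Section \ref{s6} treats Kerr--AdS and Myers--Perry--AdS. Appendix \ref{app} contains a local lemma on Wick rotation.

\section{The Klein--Gordon equation on AdS black holes}\label{s2}

\subsection{Notation}
The signature is $(+,-,\dots,-)$. Sesquilinear forms are antilinear in the first argument, and $(\cdot|\cdot)$ is the pairing of $L^2(X,g)$. A superscript $\circ$ denotes the interior. Open subsets of $X$ may meet $\p X$.

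We write $H^{\pm1,s}$ for the spaces $H^{\pm1,s}_{0,\rm b}$ of \cite{Va,Wr}. Thus $H^{1,0}$ consists of the $u\in L^2(X,g)$ whose derivatives along vector fields vanishing at $\p X$ are in $L^2(X,g)$, and $H^{-1,0}$ is its dual. The index $s$ counts further derivatives, measured by the b-pseudodifferential operators $\Psb^s$. These are interpolation scales in $s$, and $\Hc^{-1,-s}$ is dual to $\Hl^{1,s}$. Membership in $\Hl^{1,s}$ encodes the Dirichlet condition.

All b-pseudodifferential operators are properly supported, and $\WF^\Psi(B)$ is the microsupport of $B$. A b-covector lies outside $\WFb(u)$ if $Bu\in\Hl^{1,\infty}$ for some $B\in\Psb^0$ elliptic there.

\subsection{AdS black holes}
Let $\cB$ be a compact connected real analytic manifold of dimension $n-2\geq1$, and let $c_*\in(0,\infty]$. We set
\[
X=\{(U,V)\in\rr^2:\ -1\leq UV<c_*\}\times\cB,\qquad \tau=\frac{U+V}{1-UV/c_*}.
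\]
The function $\tau:X\to\rr$ is proper. We identify $\cB$ with $\{U=V=0\}$.

\begin{definition}\label{bh}
$(X,g)$ is an \emph{AdS black hole} if the following hold.
\begin{enumerate}
\item[(a)] The metric $g$ is real analytic and Lorentzian on $X^\circ$, and it is asymptotically AdS in the sense of \cite{Va}, with a boundary defining function $x$ depending only on $UV$. That is, $\tilde g=x^2g$ is smooth on $X$, and at $\p X$ it is the sum of $-dx^2$ and a Lorentzian metric of $\p X$.
\item[(b)] The maps $(U,V,\omega)\mapsto(\lambda^{-1}U,\lambda V,\omega)$, $\lambda\in\rr\setminus\{0\}$, are isometries.
\item[(c)] $d\tau$ is timelike for $\tilde g$.
\end{enumerate}
\end{definition}

We orient time by $\tau$. Fix a normalization $\kappa>0$ and put $\beta=2\pi/\kappa$. Let $\phi_t$ and $R$ be the isometries with $\lambda=\e^{\kappa t}$ and $\lambda=-1$. The flow $\phi_t$ is generated by $K=\kappa(V\p_V-U\p_U)$, and we write $D_t=-\ii K$. The map $R$ preserves $K$ and reverses the time orientation. We also set
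\[
T=\tfrac12(U+V),\quad Z=\tfrac12(V-U),\quad \Sigma=\{T=0\},\quad X^\pm=\{\pm Z>|T|\},\quad\Sigma^\pm=\Sigma\cap X^\pm .
\]
By (b), each component of $g^{-1}$ is homogeneous under $\phi_t$. Smoothness at $\cB$ then has two consequences. First,
\begin{equation}\label{atB}
g=g_0(\omega)(dT^2-dZ^2)-g_\cB\quad\text{at }\cB,
\end{equation}
with $g_0>0$ and $g_\cB$ Riemannian. Second, on $\{U=0\}$ we have $g^{UU}=g^{U\omega}=0$, while $g^{UV}$ and $\det g$ do not depend on $V$. The same holds with $U$ and $V$ exchanged.

The coordinates $T=z\sinh\kappa t$, $Z=z\cosh\kappa t$ identify $X^+$ with $\rr_t\times\Sigma^+$, and $K=\p_t$ there. Let $\p_n$ be the future unit normal to $\Sigma$, and let $\nabla$ and $d\sigma$ be the induced gradient and volume. Write $K=N\p_n+w$ with $w$ tangent to $\Sigma$, and put $d\mu=Nd\sigma$ on $\Sigma^+$. By \eqref{atB} and (a),
\begin{equation}\label{Nw}
N\asymp z,\quad |w|=O(z^2)\ \text{ near }\cB;\qquad N\asymp x^{-1},\quad |w|=O(x^{-1})\ \text{ near }\p X.
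\end{equation}
On $X^+$ we have $P=N^{-2}\p_t^2+\Gamma\p_t+h$. The operators $h$ and $\Gamma$ are defined, relative to $L^2(\mu)$, by the forms
\[
h(u,v)=\int_{\Sigma^+}\!\big(\nabla\bar u\cdot\nabla v-N^{-2}\,\overline{wu}\,wv+m^2\bar uv\big)d\mu,\qquad
\Gamma(u,v)=\int_{\Sigma^+}\!N^{-2}\big(\overline{wu}\,v-\bar u\,wv\big)d\mu .
\]
In Sections \ref{s3}--\ref{s5} we assume:
\begin{enumerate}
\item[(HR)] $K$ is timelike for $\tilde g$ at all points of $X^+$, including those of $\p X$;
\item[(PE)] $h(u,u)\geq c\|u\|^2_{L^2(\mu)}$ for some $c>0$ and all $u\in\Cc(\Sigma^{+\circ})$.
\end{enumerate}
If $m^2>0$, then (PE) follows from (HR).

\subsection{Propagators and propagation of singularities}
Let $\dN^\pm$ be the images in ${}^{\rm b}T^*X$ of the future and past directed null covectors of $\tilde g$. They are disjoint closed conic subsets of the complement of the zero section, and $\dN=\dN^+\cup\dN^-$. We use two theorems of Vasy \cite[Thms.~1.5, 1.6]{Va}.

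\begin{enumerate}
\item[(V1)] Let $s\in\rr$, and let $f\in\Hl^{-1,s+1}(X)$ be supported in $\{\pm\tau\geq\pm\tau_0\}$. Then there is a unique $u=P_\pm^{-1}f\in\Hl^{1,s}(X)$ with $Pu=f$ and the same support property. It depends continuously on $f$.
\item[(V2)] If $u\in\Hl^{1,s}$ for some $s$ and $Pu=0$, then $\WFb(u)\subset\dN$, and $\WFb(u)$ is a union of maximally extended generalized broken bicharacteristics.
\end{enumerate}

In \cite{Va}, (V1) is stated for a proper time function which is strictly monotone and onto $\rr$ along every broken bicharacteristic, the latter being parametrized by $\rr$. Each slab $\{|\tau|\leq C\}$ of $X$ embeds in such a spacetime: trivialize $X$ along a timelike vector field tangent to $\p X$, and freeze the metric for large $|\tau|$. So (V1) holds on $X$ by exhaustion. Likewise, each maximally extended broken bicharacteristic meets $\Sigma$, and by continuity it stays in one of the sets $\dN^\pm$.

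Let $G=P_+^{-1}-P_-^{-1}$ and
\[
\cY=\{u\in\Hl^{1,\infty}(X):Pu=0\}.
\]
By \cite[Prop.~3.1]{Wr} and its proof, $G^*=-G$ and $G\Hc^{-1,\infty}=\cY$. Moreover, $G[P,\chi]=1$ on $\cY$ whenever $\chi$ is smooth and equals $0$ in the far past and $1$ in the far future.

\subsection{Cauchy data}
Let $\cC$ be the completion of $\Cc(\Sigma^\circ)^2$ for the norm
\[
\|(u_0,u_n)\|_\cC^2=\int_\Sigma\big(|\nabla u_0|^2+|u_0|^2+|u_n|^2\big)x^{-1}d\sigma .
\]
Let $\cC_0$ be the closure of $\Cc(\Sigma^\circ\setminus\cB)^2$, that is, the subspace on which $u_0|_\cB=0$. The map $\gamma u=(u,\p_nu)|_\Sigma$ is continuous from $\Hl^{1,2}$ to $\cC$. The charge form is
\[
q(u,v)=-\ii\int_\Sigma(\bar u_0v_n-\bar u_nv_0)\,d\sigma ,
\]
and we write $q(u,v)=q(\gamma u,\gamma v)$ for functions. Green's formula gives
\begin{equation}\label{green}
q(Gf,u)=\ii(f|u),\qquad f\in\Hc^{-1,\infty}(X),\ u\in\cY .
\end{equation}
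In particular $\gamma$ is injective on $\cY$. Its range contains $\Cc(\Sigma^\circ)^2$: solve for a short time in the interior, and apply $G[P,\chi]$.

\subsection{Two-point functions}
Let $O\subset X$ be open. An operator on $O$ is \emph{regularizing} if it is continuous from $\Hc^{-1,-\infty}(O)$ to $\Hl^{1,\infty}(O)$. Following \cite[Def.~5.1]{Wr}, we say that $(\zeta_1,\zeta_2)\notin\WFb'(\Lambda)$ if $B_1\Lambda B_2^*$ is regularizing for some $B_i\in\Psb^0$ elliptic at $\zeta_i$. We use the following local fact \cite[Lem.~5.3, Prop.~5.5]{Wr}: if $\WFb'(\Lambda)$ is disjoint from $\WF^\Psi(B_1)\times\WF^\Psi(B_2)$, then $B_1\Lambda B_2^*$ is regularizing.

\begin{definition}
\emph{Two-point functions} on $O$ are continuous operators $\Lambda^\pm:\Hc^{-1,-\infty}(O)\to\Hl^{1,-\infty}(O)$ such that
\[
P\Lambda^\pm=\Lambda^\pm P=0,\qquad\Lambda^+-\Lambda^-=\ii G,\qquad\Lambda^\pm\geq0.
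\]
They are \emph{holographic Hadamard} if they satisfy \eqref{had}, and \emph{invariant} if they commute with $\phi_t^*$.
\end{definition}

If $\Lambda^\pm$ are invariant on $X^+$ and $f\in\Hc^{-1,\infty}(X^+)$, Bochner's theorem gives positive measures $\mu^\pm_f$ such that
\[
(f|\Lambda^\pm\phi_t^*f)=\int\e^{\ii t\lambda}d\mu_f^\pm(\lambda).
\]
We call $\Lambda^\pm$ \emph{$\beta'$-KMS} on $X^+$ if $d\mu_f^-=\e^{-\beta'\lambda}d\mu_f^+$ for all such $f$.

We call an operator $S$ a \emph{regular bisolution} if it is regularizing and hermitian and $PS=0$.

\begin{lemma}\label{diff}
\begin{enumerate}
\item If $\Lambda^\pm$ and $\tilde\Lambda^\pm$ are holographic Hadamard on $O$, then $S=\Lambda^+-\tilde\Lambda^+=\Lambda^--\tilde\Lambda^-$ is a regular bisolution on $O$.
\item A regular bisolution $S$ on $X$ vanishes if $(f|Sf')=0$ for all $f,f'\in\Cc(X^{+\circ}\cup X^{-\circ})$.
\end{enumerate}
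\end{lemma}
\begin{proof}
Part (1) is \cite[Prop.~5.13]{Wr}: the set $\WFb'(S)$ lies in two disjoint sets, so it is empty.

For (2), take $f'$ as in the statement. Then $Sf'\in\cY$ has zero Cauchy data on $\Sigma\setminus\cB$, hence on $\Sigma$, so $Sf'=0$. As $S$ is hermitian, $Sf$ vanishes on $X^+\cup X^-$ for every $f$. The same argument then gives $Sf=0$.
\end{proof}

\section{The exterior dynamics}\label{s3}

\subsection{The energy space}
Let $\cV$ be the completion of $\Cc(\Sigma^{+\circ})$ for the norm $(\int(|\nabla u|^2+|u|^2)d\mu)^{1/2}$, and let $\cH=L^2(\Sigma^+,N^{-2}d\mu)$. We record some consequences of \eqref{Nw}.
\begin{itemize}
\item By (HR), $\sup|w|/N<1$. Together with (PE), this shows that $h$ defines an equivalent norm on $\cV$.
\item The form $\Gamma$ is bounded on $\cV\times\cV$, because $N^{-2}|w|$ is bounded.
\item Functions that are smooth up to $\cB$ and vanish near $\p X$ belong to $\cV$. To see this, use cutoffs $\chi(\log z/\log\epsilon)$.
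\item $\Cc(\Sigma^{+\circ})$ is dense in $\cV\cap\cH$. To see this, use cutoffs $\chi(z/\epsilon)$.
\item By Hardy's inequality, $\cV\subset L^2(d\sigma)$.
\end{itemize}
The energy space is $\cE=\cV\oplus\cH$, with $\|v\|_\cE^2=h(v_0,v_0)+\|v_1\|^2_\cH$. We define
\[
Lv=-\ii\big(v_1,\,-N^2(hv_0+\Gamma v_1)\big)
\]
on the set of $v\in\cE$ for which the right hand side, computed in distributions, lies in $\cE$.

\begin{lemma}
The operator $L$ is self-adjoint and injective, and $\overline{Lv}=-L\bar v$.
\end{lemma}
\begin{proof}
Let $v,v'\in\Dom L$. By density of test functions in $\cV\cap\cH$,
\[
(v'|\ii Lv)_\cE=h(v_0',v_1)-h(v_1',v_0)-\Gamma(v_1',v_1),
\]
and this form is anti-hermitian. The equation $(1\mp\ii L)v=f$ is equivalent to
\[
v_0=f_0\pm v_1,\qquad (N^{-2}\pm\Gamma+h)v_1=N^{-2}f_1\mp hf_0 .
\]
It is solvable by the Lax--Milgram theorem on $\cV\cap\cH$. So $L$ is self-adjoint. If $Lv=0$, then $v_1=0$ and $hv_0=0$, so $v=0$. The last assertion holds because $h$ and $\Gamma$ are real.
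\end{proof}

For $v\in\cE$, let $\cU v$ be the function $(t,y)\mapsto(\e^{\ii tL}v)_0(y)$ on $X^+$. It belongs to $\Hl^{1,0}(X^+)$ and solves $P\cU v=0$.

For $u\in\cC$ we put $u^+=(u_0,Nu_n+wu_0)|_{\Sigma^+}$ and $u^-=(R^*u)^+$. For a function $u$ this means $u^+=(u,Ku)|_{\Sigma^+}$. The maps $u\mapsto u^\pm$ are bounded from $\cC$ to $\cE$. The part of $q$ that comes from $\Sigma^+$ is
\[
q_+(v,v')=-\ii\big((v_0|v_1')_\cH-(v_1|v_0')_\cH+\Gamma(v_0,v_0')\big),
\]
and we have $q(u,u')=q_+(u^+,u'^+)-q_+(u^-,u'^-)$.

\begin{lemma}\label{ext}
\begin{enumerate}
\item There are bounded maps $\cC_0\ni u\mapsto\hat u^\pm\in\Dom L$ such that $L\hat u^\pm=u^\pm$ and $q_+(u^\pm,v)=(\hat u^\pm|v)_\cE$ for all $v\in\cE$.
\item If $u\in\Hl^{1,\infty}(X)$ and $Pu=0$ on $X^+$, then $(\phi_t^*u)^+=\e^{\ii tL}u^+$. In particular $u=\cU u^+$ on $X^+$.
\item If $f\in\Hc^{-1,\infty}(X^+)$ and $u=Gf$, then $u^-=0$, $\gamma u\in\cC_0$, and $(\hat u^+|v)_\cE=\ii(f|\cU v)$ for all $v\in\cE$.
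\end{enumerate}
\end{lemma}
\begin{proof}
(1) For $u\in\cC_0$, Hardy's inequality gives $u_0\in\cV\cap\cH$. Together with $\cV\subset L^2(d\sigma)$, this gives $|q_+(u^+,v)|\leq C\|u\|_\cC\|v\|_\cE$. Let $\hat u^+$ be the vector representing this functional. For $v\in\Dom L$, the definitions give $q_+(u^+,Lv)=(u^+|v)_\cE$. Hence $\hat u^+\in\Dom L$ and $L\hat u^+=u^+$. The case of $u^-$ follows by reflection.

(2) The field $K$ is complete and tangent to $\p X$, so $v(t)=(\phi_t^*u)^+$ is a smooth $\cE$-valued function. The equation $Pu=0$ says that $v(t)\in\Dom L$ and $v'(t)=\ii Lv(t)$.

(3) If $u'\in\cY$ has data in $\Cc(\Sigma^{-\circ})^2$, then $u'=0$ on $X^+$ by (2). So $q(u,u')=0$ by \eqref{green}. Hence $\gamma u=0$ on $\Sigma^-$, and $u|_\cB=0$ by continuity. For $v=u'^+$ with $u'\in\cY$, the last identity is \eqref{green}. Such $v$ are dense in $\cE$.
\end{proof}

\subsection{Absolute continuity}

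\begin{proposition}\label{ac}
The spectrum of $L$ is purely absolutely continuous.
\end{proposition}
\begin{proof}
\emph{Step 1.} We claim that for $u\in\cY$,
\begin{equation}\label{flux}
\int_{\rr\times\cB}\Big(|Ku(0,\e^{\kappa t},\omega)|^2+|Ku(-\e^{-\kappa t},0,\omega)|^2\Big)dt\,d\omega\leq C\|u^+\|^2_\cE .
\end{equation}
Let $\chi\in\Cc((-\frac12,\frac12))$ be non-negative and equal to $1$ near $0$. For small $\epsilon>0$, the hypersurface $\Sigma'=X^+\cap\{T=\epsilon\chi(Z)\}$ is spacelike and meets each orbit of $K$ in $X^+$ once. So it can be written as $\{t'=0\}$ with $t'=t-F(y)$.

Consider the conserved energy current of $u$ associated with $K$, normalized so that its flux through $\Sigma^+$ is $\|u^+\|_\cE^2$. Its flux through $\Sigma'$ is
\[
\int g^{-1}(dt',dt')|Ku|^2d\mu+h(u|_{\Sigma'},u|_{\Sigma'}).
\]
Indeed, $h$ involves $g^{-1}$ only on covectors that annihilate $K$, so it is the same for all slices. Near $\cB$ the function $u|_{\Sigma'}$ is smooth in $(z^2,\omega)$. Hence it belongs to $\cV$, and the flux is non-negative.

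The region between $\Sigma^+$ and $\Sigma'$ is relatively compact in $X^\circ$, and the rest of its boundary is $\{U=0,\ 0<V<2\epsilon\}$. The flux density there is comparable to $|Ku|^2dt\,d\omega$. So the divergence theorem bounds the first integral in \eqref{flux} over $\e^{\kappa t}<2\epsilon$. Now replace $u$ by $\phi_{t_0}^*u$, which has the same energy, and let $t_0\to\infty$. The second integral is treated in the same way.

\emph{Step 2.} Let $\psi$ be a test function supported near $\cB$, and set
\[
\ell_\psi(v)=\int_{X^+}(\cU v)\,PK\psi\;d\mathrm{vol}_g .
\]
At time $t$ the integrand is supported in $z\leq C\e^{-\kappa|t|}$. So the integral converges absolutely, and $\ell_\psi=(\xi_\psi|\cdot)_\cE$ for some $\xi_\psi\in\cE$. For the same reason, the extension of $\cU v$ by zero is integrable near $\cB$.

Suppose $v=u^+$ with $u\in\cY$. Green's formula turns $\ell_\psi(v)$ into integrals over the two horizons bounding $X^+$. On $\{U=0\}$ the integrand is $u\,\p_VK\psi-K\psi\,\p_Vu$, times a density independent of $V$. Since $K\psi=0$ on $\cB$, we can integrate by parts in $V$ with no boundary term. Therefore
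\[
|\ell_\psi(\e^{\ii tL}v)|\leq C\int_{\rr\times\cB}|K\psi(0,\e^{\kappa t'},\omega)|\,|Ku(0,\e^{\kappa(t+t')},\omega)|\,dt'd\omega+(\text{the same on }\{V=0\}).
\]
The first factor is integrable in $t'$, uniformly in $\omega$. Young's inequality and \eqref{flux} give
\[
\int_\rr|(\xi_\psi|\e^{\ii tL}v)_\cE|^2dt\leq C\|v\|_\cE^2 .
\]
This extends to all $v\in\cE$ by Fatou's lemma. Taking $v=\xi_\psi$, we see that the spectral measure of $\xi_\psi$ is absolutely continuous.

\emph{Step 3.} Let $v$ belong to the singular subspace of $L$ and have compact spectral support. It suffices to show that $v=0$. Let $u$ be the extension of $\cU v$ by zero. By Step 2, $\ell_\psi(v)=0$ for all $\psi$, which means that $PKu=0$ near $\cB$.

We now use Holmgren's theorem \cite[Thm.~8.6.5]{Ho}: a distributional solution of an equation with analytic coefficients which vanishes on one side of a non-characteristic hypersurface vanishes near it. The distribution $Ku$ vanishes for $Z<0$, and $\{Z=0\}$ is non-characteristic at $\cB$ by \eqref{atB}. Hence $Ku=0$ near $\cB$.

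On $X^+$, the function $Ku=\ii\,\cU Lv$ is analytic in $t$ with values in $\cV$. So its support in $X^{+\circ}$ is $\rr\times F$ for a closed set $F\neq\Sigma^{+\circ}$. Suppose $F\neq\emptyset$. As $\Sigma^{+\circ}$ is connected, there is a coordinate ball disjoint from $F$ whose boundary touches $F$. The cylinder over that boundary is non-characteristic by (HR), which contradicts Holmgren's theorem. Thus $\cU Lv=0$. It follows that $Lv=0$, and so $v=0$.
\end{proof}

\subsection{Conormal regularity}
Let $\cE^\infty=\bigcap_k\Dom L^k$, with its Fr\'echet topology. By Lemma \ref{ext}, $L^ku^\pm=(D_t^ku)^\pm$ for $u\in\cY$. So $u\mapsto u^\pm$ is continuous from $\cY$ to $\cE^\infty$.

\begin{lemma}\label{reg}
\begin{enumerate}
\item $\cU$ is continuous from $\cE^\infty$ to $\Hl^{1,\infty}(X^+)$.
\item If the spectral support of $v\in\cE$ lies in $\pm[0,\infty)$, then $\WFb(\cU v)\subset\dN^\pm$.
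\end{enumerate}
\end{lemma}
\begin{proof}
By (V2), $\WFb(\cU v)\subset\dN$. Let $\lambda$ be the covariable of $t$. By (HR), $\pm\lambda>0$ on $\dN^\pm$ over $X^+$, including at $\p X$.

(1) If $v\in\cE^\infty$, then $D_t^k\cU v\in\Hl^{1,0}$ for all $k$. The operator $D_t^k\in\Psb^k$ is elliptic on $\dN$, so $\WFb(\cU v)=\emptyset$. Continuity follows from the closed graph theorem.

(2) By complex conjugation it suffices to treat the upper sign. Let $\zeta\in\dN^-$. Choose a $t$-independent b-symbol of order $0$ which is elliptic at $\zeta$ and supported where $\lambda\leq-1$ and the other covariables are $O(|\lambda|)$. Quantize it using the ordinary Fourier transform in $t$. The resulting operator $B_0$ is a Fourier multiplier in $t$ with values in $\Psb^{-\infty}(\Sigma^+)$. The function $\cU v$ is bounded with values in $\cV$, and its Fourier transform is supported in $\lambda\geq0$. Hence $B_0\cU v=0$.

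Cutting off the kernel of $B_0$ near $t=t'$ gives a properly supported $B\in\Psb^0$ elliptic at $\zeta$. By integration by parts in $\lambda$, the kernel of $B-B_0$ is a Schwartz function of $t-t'$ with values in $\Psb^{-\infty}(\Sigma^+)$. So $B\cU v\in\Hl^{1,\infty}$.
\end{proof}

\section{The Hartle--Hawking two-point functions}\label{s4}

\subsection{Extension across the bifurcation surface}
Let $p(\lambda)=\big(\lambda/(1-\e^{-\beta\lambda})\big)^{1/2}$. This function is positive and $O(\langle\lambda\rangle^{1/2})$, and it satisfies
\begin{equation}\label{planck}
p(\lambda)^2-p(-\lambda)^2=\lambda,\qquad p(-\lambda)=\e^{-\beta\lambda/2}p(\lambda),\qquad\int_0^{\beta/2}\e^{-2\alpha\lambda}p(\lambda)^2d\alpha=\tfrac12 .
\end{equation}
We define bounded maps $\Pi_\pm:\cC_0\to\cE$ by
\begin{equation}\label{Pi}
\Pi_\pm u=p(\pm L)\hat u^+-p(\mp L)\hat u^- .
\end{equation}
They describe the double KMS state of \cite{Ka85}. From \eqref{planck} and Lemma \ref{ext}(1),
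\begin{equation}\label{ccr}
(\Pi_+u|\Pi_+v)_\cE-(\Pi_-u|\Pi_-v)_\cE=q(u,v),\qquad\Pi_-\bar u=-\overline{\Pi_+u}.
\end{equation}

Near $\cB$, the coefficients of $P$ extend holomorphically in $T$. Let $\PE$ be the operator obtained by substituting $T=\ii s$. For a small $\epsilon>0$ we consider it on
\[
\DD=\{(s,Z):\ s>0,\ s^2+Z^2<\epsilon^2\}\times\cB .
\]
In the polar coordinates $s=z\sin\kappa\alpha$, $Z=z\cos\kappa\alpha$, with $0<\alpha<\beta/2$, the operator $\PE$ is obtained from $P$ by substituting $t=\ii\alpha$. The density $d\alpha\,d\mu$ is smooth and positive in $(s,Z,\omega)$. The value $\beta=2\pi/\kappa$ enters at this point.

By a \emph{test function on $\DD$} we mean a function $\psi$ which is smooth up to $s=0$ and supported in $s^2+Z^2<\epsilon^2$. We write $\gE\psi$ for the Cauchy data of any function $u$ with $u=\psi$ and $\p_Tu=-\ii\p_s\psi$ on $\Sigma$.

\begin{proposition}\label{wick}
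The maps $\Pi_\pm$ have bounded extensions $\cC\to\cE$ which satisfy \eqref{ccr} and
\begin{equation}\label{est}
\|\Pi_+\overline{\gE\psi}\|_\cE\leq C\|\PE\psi\|_{L^2(\DD)}
\end{equation}
for all test functions $\psi$ on $\DD$.
\end{proposition}
\begin{proof}
Let $\xi\in\cE$ have compact spectral support. Put $v(\alpha)=\e^{-\alpha L}p(L)\xi$, and let $u_\xi$ be its first component, viewed as a function on $\DD$. The second component is $-\ii\p_\alpha u_\xi$, and $\PE u_\xi=0$. By \eqref{Nw} and \eqref{planck},
\begin{equation}\label{H1}
\|u_\xi\|^2_{H^1(\DD)}\leq C\int_0^{\beta/2}\|v(\alpha)\|_\cE^2\,d\alpha=\tfrac C2\|\xi\|_\cE^2 .
\end{equation}
The same bound holds on a slightly larger half-disc.

Suppose first that $\psi$ vanishes near $\{s=Z=0\}$. Put $\Psi(\alpha)=(\psi,-\ii\p_\alpha\psi)(\alpha,\cdot)$ and $u=\gE\psi$. On $s=0$ we have $-\ii\p_\alpha=-\ii\kappa Z\p_s$, which corresponds to $K$. Hence $\Psi(0)=u^+$ and $\Psi(\beta/2)=u^-$. Differentiating, we get
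\[
\frac{d}{d\alpha}\,q_+\big(\overline{\Psi(\alpha)},v(\alpha)\big)=-\int u_\xi\,\PE\psi\,d\mu .
\]
We integrate in $\alpha$, using $v(\beta/2)=p(-L)\xi$ and Lemma \ref{ext}(1). The result is
\begin{equation}\label{egreen}
(\Pi_+\overline{\gE\psi}\,|\,\xi)_\cE=\int_{\DD}u_\xi\,\PE\psi\;d\alpha\,d\mu .
\end{equation}

An $H^1$ solution of $\PE u_\xi=0$ has a trace in $H^{1/2}_{\rm loc}$ and a conormal derivative in $H^{-1/2}_{\rm loc}$ on $\{s=0\}$. Both are controlled by its $H^1$ norm, and Green's formula holds with these traces \cite{LM}. So for \emph{every} test function $\psi$, the right hand side of \eqref{egreen} depends only on $\gE\psi$. By \eqref{H1} it is bounded by $C\|\xi\|_\cE\|\gE\psi\|_{H^{1/2}\oplus H^{-1/2}}$.

Let $\chi(Z)$ be supported in $|Z|<\epsilon$ and equal to $1$ near $0$, and put
\[
\|u\|_*=\|\chi u\|_{H^{1/2}\oplus H^{-1/2}}+\|(1-\chi)u\|_\cC\leq C\|u\|_\cC .
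\]
We have shown that $\|\Pi_+u\|_\cE\leq C\|u\|_*$ on $\Cc(\Sigma^\circ\setminus\cB)^2$. By \eqref{ccr} the same holds for $\Pi_-$. This space is dense in $\cC$ for $\|\cdot\|_*$, because $\cB$ has codimension one in $\Sigma$ and so carries no $H^{1/2}$ trace. The form $q$ is also continuous for $\|\cdot\|_*$.

Therefore $\Pi_\pm$, \eqref{ccr} and \eqref{egreen} extend by continuity, and the extensions agree with \eqref{Pi} on $\cC_0$. Finally, \eqref{est} follows from \eqref{egreen} and \eqref{H1}.
\end{proof}

\subsection{Singularities of one-particle solutions}
The map $\gamma G$ is continuous from $\Hc^{-1,3}(X)$ to $\cC$. So we can define continuous maps $W_\pm:\cE\to\Hl^{1,-3}(X)$ by
\[
(f|W_\pm\xi)=(\Pi_\pm\gamma Gf|\xi)_\cE .
\]
They satisfy $PW_\pm=0$ and $W_-\xi=-\overline{W_+\bar\xi}$.

\begin{proposition}\label{oneparticle}
For all $\xi\in\cE$, we have $\WFb(W_\pm\xi)\subset\dN^\pm$.
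\end{proposition}
\begin{proof}
It suffices to treat $W_+$. By (V2), it suffices to prove the inclusion over $\Sigma=\Sigma^+\cup\Sigma^-\cup\cB$.

We use Lemma \ref{ext}(3) and $R^*G=-GR^*$. On $X^+$ they give
\[
W_+\xi=\ii(D_t+\ii)\,\cU(L+\ii)^{-1}p(L)\xi,\qquad R^*W_+\xi=\ii(D_t+\ii)\,\cU(L+\ii)^{-1}p(-L)\xi ,
\]
first for $\xi\in\Dom L$ and then for all $\xi$ by continuity. The function $p$ decays exponentially at $-\infty$. So $(L+\ii)^{-1}p(\pm L)\xi$ is the sum of a vector in $\cE^\infty$ and a vector with spectral support in $\pm[0,\infty)$. By Lemma \ref{reg}, over $X^+$ we have
\[
\WFb(W_+\xi)\subset\dN^+,\qquad\WFb(R^*W_+\xi)\subset\dN^-.
\]
Since $R$ exchanges $\dN^+$ and $\dN^-$, this proves the inclusion over $\Sigma^+\cup\Sigma^-$.

Now let $u\in\cY$ have Cauchy data $\overline{\gE\psi}$. Put $f=[P,\chi]u$, where $\chi$ passes from $0$ to $1$ in a thin slab around $\Sigma$. Then $f\in\Cc(X^\circ)$ and $Gf=u$. Green's formula in the interior gives
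\[
q(\overline{\gE\psi},\gamma W_+\xi)=\ii(f|W_+\xi)=\ii(\Pi_+\overline{\gE\psi}\,|\,\xi)_\cE .
\]
By \eqref{est}, the solution $W_+\xi$ satisfies the hypothesis of Lemma \ref{local}. That lemma gives the inclusion over $\cB$.
\end{proof}

\subsection{The holographic Hadamard condition}

\begin{theorem}\label{exist}
Let $(X,g)$ be an AdS black hole satisfying {\rm(HR)} and {\rm(PE)}. Then $\Lambda^\pm_\HH=W_\pm W_\pm^*$ extend to invariant holographic Hadamard two-point functions on $X$. They are $\beta$-KMS on $X^+$, and the associated quasi-free state is pure.
\end{theorem}
\begin{proof}
We drop the subscript $\HH$. On $\Hc^{-1,\infty}$, the operators $\Lambda^\pm$ are positive and satisfy $P\Lambda^\pm=\Lambda^\pm P=0$. By \eqref{ccr} and \eqref{green}, $\Lambda^+-\Lambda^-=\ii G$.

\emph{Mapping properties.} Let $B\in\Psb^0$ be compactly supported, with $\WF^\Psi(B)\cap\dN^\pm=\emptyset$. By Proposition \ref{oneparticle} and the closed graph theorem, $BW_\pm$ is continuous from $\cE$ to $\Hl^{1,\infty}$. By duality, $W_\pm^*B^*$ is continuous from $\Hc^{-1,-\infty}$ to $\cE$.

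Given a compact set, choose $B_\pm$ with $\WF^\Psi(B_\pm)\cap\dN^\mp=\emptyset$ and such that $B_+^*+B_-^*=1$ on distributions supported in that set. On such distributions,
\[
\Lambda^+=W_+(W_+^*B_-^*)+W_-(W_-^*B_+^*)+\ii GB_+^* .
\]
Hence for each $l$ there is an $l'$ such that $\Lambda^+$ extends continuously from $\Hc^{-1,-l}$ to $\Hl^{1,-l'}$. The same holds for $\Lambda^-$. So $\Lambda^\pm$ are two-point functions.

\emph{Wave front set.} Let $\WF^\Psi(B)\cap\dN^\pm=\emptyset$, with $B$ compactly supported. Then $B\Lambda^\pm$ maps $\Hc^{-1,3}$ to $\Hl^{1,k}$ for every $k$, and it maps $\Hc^{-1,-l}$ to $\Hl^{1,-l'}$. We interpolate with $l$ fixed and let $k\to\infty$. This shows that $B\Lambda^\pm$ maps $\Hc^{-1,-l+1}$ to $\Hl^{1,\infty}$. As $l$ is arbitrary, $B\Lambda^\pm$ is regularizing, and so is its adjoint $\Lambda^\pm B^*$. This proves \eqref{had}.

\emph{Invariance and the KMS property.} If $u\in\cY$ and $\gamma u\in\cC_0$, then Lemma \ref{ext} and \eqref{Pi} give
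\[
\Pi_\pm\gamma\phi_t^*u=\e^{\ii tL}\Pi_\pm\gamma u.
\]
So the holographic Hadamard pairs $\Lambda^\pm$ and $\phi_t^*\Lambda^\pm\phi_{-t}^*$ agree on test functions supported in $X^+\cup X^-$. By Lemma \ref{diff} they are equal.

For $f\in\Hc^{-1,\infty}(X^+)$ and $u=Gf$, the measure $\mu_f^\pm$ is $p(\pm\lambda)^2$ times the spectral measure of $\hat u^+$. The KMS property now follows from \eqref{planck}.

\emph{Purity.} Consider the vectors $\hat u^+$ with $u\in\cY$ and $u^-=0$. They form a subspace $\mathcal F\subset\Dom L$ which is invariant under $\e^{\ii tL}$. It is dense, since $q_+(v',v)=0$ for all test data $v'$ forces $v=0$. Hence $\mathcal F$ is a core for $L$.

By reflection, the pairs $(\hat u^+,\hat u^-)$ with $u\in\cY$ and $\gamma u\in\cC_0$ include all of $\mathcal F\oplus\mathcal F$. The $2\times2$ matrix of functions of $L$ in \eqref{Pi} has determinant $-L$, which is injective. Therefore $(\Pi_+,\Pi_-)\gamma\cY$ is dense in $\cE\oplus\cE$.

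By the second identity in \eqref{ccr}, $\Pi_+\gamma$ then maps the real solutions onto a dense subset of $\cE$. This is the criterion for purity of a quasi-free state \cite[App.~A]{KW}.
\end{proof}

\section{Uniqueness and return to equilibrium}\label{s5}

\subsection{Decay of regular bisolutions}
We write $f_t=\phi_{-t}^*f$, so that $(f_t|u)=(f|\phi_t^*u)$.

\begin{proposition}\label{decay}
Let $S$ be a regular bisolution on $X$. Suppose that each of $f,f'$ belongs to $\Hc^{-1,-\infty}(X^+)$ or to $\Hc^{-1,-\infty}(X^-)$. Then $(f_t|Sf_t')\to0$ as $t\to+\infty$.
\end{proposition}
\begin{proof}
Let $f\in\Hc^{-1,-\infty}(X^\pm)$. By Lemmas \ref{ext}(2) and \ref{reg}(1), there are $k\in\mathbb N$ and $\xi_f\in\cE$ such that
\begin{equation}\label{rep}
(f_t|u)=\big(\xi_f\,\big|\,\e^{\ii tL}((D_t+\ii)^ku)^\pm\big)_\cE,\qquad u\in\cY .
\end{equation}
So the functionals $(f_t|\cdot)$ are equicontinuous on $\cY$. By Proposition \ref{ac} and the Riemann--Lebesgue lemma, they tend to $0$ pointwise. The same holds for $f'$.

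Put $u_t=Sf'_t\in\cY$. For $f''\in\Hc^{-1,-\infty}(X)$ we have $(f''|u_t)=\overline{(f'_t|Sf'')}$. Since $S$ is regularizing, this is bounded uniformly in $t$ for $f''$ in bounded sets, and it tends to $0$ for each $f''$. Hence $u_t$ is bounded in $\cY$ and tends to $0$ in distributions. Boundedness then implies that $u_t\to0$ in $C^\infty(X^\circ)$. The same is true of $D_t^ju_t$ for each $j$.

It remains to prove convergence in energy. Let $u\in\cY$. Since $K$ vanishes on $\cB$, we have $\gamma D_tu\in\cC_0$. Lemma \ref{ext}(1) and the injectivity of $L$ then give $\|u^\pm\|_\cE^2=q_+((D_tu)^\pm,u^\pm)$. Therefore
\[
\|u^\pm\|^2_\cE\leq\int_\Sigma\big(|Ku|\,|\p_nu|+|\p_nKu|\,|u|\big)d\sigma .
\]
The norm of $\cC$ carries the weight $x^{-1}$. So the region $x<\delta$ contributes at most $2\delta\|\gamma u\|_\cC\|\gamma Ku\|_\cC$.

We apply this to $u=(D_t+\ii)^ku_t$. The region $x<\delta$ contributes $O(\delta)$ uniformly in $t$, and the contribution of the rest tends to $0$. Thus $\|((D_t+\ii)^ku_t)^\pm\|_\cE\to0$, and \eqref{rep} concludes the proof.
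\end{proof}

\subsection{Consequences for two-point functions}

\begin{theorem}\label{unique}
Under the hypotheses of Theorem \ref{exist}, $\Lambda^\pm_\HH$ are the only invariant holographic Hadamard two-point functions on $X$.
\end{theorem}
\begin{proof}
By Lemma \ref{diff}(1), the difference $S$ of two such pairs is an invariant regular bisolution. For $f,f'$ as in Proposition \ref{decay}, we get $(f|Sf')=(f_t|Sf'_t)\to0$. So $S=0$ by Lemma \ref{diff}(2).
\end{proof}

By \cite{Ka93}, a state with the two-point function of a pure quasi-free state is equal to that state. So for the real field, Theorem \ref{unique} also gives uniqueness among states that are not assumed to be quasi-free.

\begin{theorem}\label{therm}
Assume the hypotheses of Theorem \ref{exist}. Let $O$ be an open neighborhood of $\overline{X^+}\cap\{\tau\geq\tau_0\}$ for some $\tau_0$, and let $\Lambda^\pm$ be holographic Hadamard two-point functions on $O$. Then $S=\Lambda^\pm-\Lambda^\pm_\HH$ is regularizing on $O$, and
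\[
\lim_{t\to+\infty}(f_t|Sf'_t)=0,\qquad f,f'\in\Hc^{-1,-\infty}(X^+).
\]
\end{theorem}
\begin{proof}
By Lemma \ref{diff}(1), $S$ is a regular bisolution on $O$. We may assume $\tau_0>0$. Let $\chi(\tau)$ equal $0$ for $\tau\leq\tau_0$ and $1$ for $\tau\geq\tau_0+1$. Let $\chi_1\in C^\infty(X)$ be supported in $O$ and equal to $1$ near $\overline{X^+}\cap\{\tau\geq\tau_0\}$. The operator $\chi_1[P,\chi]$ has compact support in $O$, and we put $I=G\chi_1[P,\chi]$.

Let $u\in\Hl^{1,\infty}(O)$ solve $Pu=0$. The function
\[
P_+^{-1}\chi_1[P,\chi]u-\chi_1\chi u\in\Hl^{1,\infty}(X)
\]
is annihilated by $P$ on $X^+$ and vanishes near $\Sigma$. By Lemma \ref{ext}(2), it vanishes on $X^+$. Hence $Iu=u$ on $O_1=X^+\cap\{\tau>\tau_0+1\}$.

Now $ISI^*$ is a regular bisolution on $X$. For $f,f'$ supported in $O_1$,
\[
(f|ISI^*f')=(f|SI^*f')=(ISf|f')=(f|Sf').
\]
For large $t$, both $f_t$ and $f'_t$ are supported in $O_1$. So the theorem follows from Proposition \ref{decay}.
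\end{proof}

\begin{remark}
Taking for $f,f'$ derivatives of a Dirac mass gives convergence of the Wick square and of the stress-energy tensor at each point of $X^{+\circ}$.

By \cite[Prop.~3.7]{Wr}, evaluation of $x^{-\frac{n-1}2-\nu}u$ at a boundary point is a continuous functional on solutions in $\Hl^{1,\infty}(X^+)$. By the Hahn--Banach theorem it is represented by some $f\in\Hc^{-1,-\infty}(X^+)$. So the difference of the boundary two-point functions also tends to zero pointwise.

Only the region $O$ enters Theorem \ref{therm}. It therefore applies to a black hole formed by collapse, provided that its metric and causal propagator agree on $O$ with those of $X$.
\end{remark}

\section{Rotating black holes}\label{s6}

\subsection{The Kerr--AdS metric}
Let $M>0$ and $|a|<1$, and set
\[
\begin{gathered}
A=r^2+a^2,\quad\rho^2=r^2+a^2\cos^2\theta,\quad\Xi=1-a^2,\\
\Delta=A(1+r^2)-2Mr,\quad\Delta_\theta=1-a^2\cos^2\theta .
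\end{gathered}
\]
In Boyer--Lindquist coordinates, the inverse metric and the volume form are
\[
\rho^2g^{-1}=\frac{(A\p_t+a\Xi\p_\phi)^2}{\Delta}-\Delta\p_r^2-\Delta_\theta\p_\theta^2-\frac{(a\sin^2\!\theta\,\p_t+\Xi\p_\phi)^2}{\Delta_\theta\sin^2\theta},\qquad d\mathrm{vol}_g=\frac{\rho^2}{\Xi}\,dt\,dr\,d\omega,
\]
where $d\omega$ is the round measure on $\cB=\mathbb S^2$. Non-extremality means that $\Delta$ has a positive root and that its largest root $r_+$ is simple. Let $r_-\geq0$ be the next root. A subscript $+$ denotes evaluation at $r_+$. We put
\[
\Omega=\frac{a\Xi}{A_+},\qquad\kappa=\frac{\Delta'(r_+)}{2A_+},\qquad\varphi=\phi-\Omega t,\qquad K=\p_t+\Omega\p_\phi .
\]

It is convenient to modify the usual tortoise coordinate. Let
\[
Q=A^2-a^2\Delta=\Xi r^2A+2Ma^2r>0,\qquad r_*=-\int_r^\infty\frac{\sqrt Q}{\Delta}\,dr,
\]
and set $U=-\e^{\kappa(r_*-t)}$ and $V=\e^{\kappa(r_*+t)}$. The residue of $\sqrt Q/\Delta$ at $r_+$ is $1/2\kappa$. So $UV=-\e^{2\kappa r_*}$ is $r_+-r$ times a positive analytic function on $(r_-,\infty)$. It defines a diffeomorphism from $(r_-,\infty]$ onto an interval $[-1,c_*)$. In the coordinates $(U,V,\theta,\varphi)$,
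\begin{equation}\label{inv}
\rho^2g^{-1}=-\frac{4\kappa^2Q\,UV}{\Delta}\,\p_U\p_V+\frac{a^2\Xi\cos^2\theta}{\Delta_\theta}K^2-2\Omega J_1\,K\p_\varphi-\Delta_\theta\p_\theta^2-J_2\,\p_\varphi^2,
\end{equation}
where
\[
J_1=\frac{A(r^2-r_+^2)}{\Delta}+\frac{\rho_+^2}{\Delta_\theta},\qquad J_2=\frac{\Xi^2}{A_+^2}\Big(\frac{\rho_+^4}{\Delta_\theta\sin^2\theta}-\frac{a^2(r^2-r_+^2)^2}{\Delta}\Big).
\]
The right hand side of \eqref{inv} is analytic and non-degenerate across $r=r_+$. It is also regular at the poles, since $J_2-\Delta_\theta\sin^{-2}\theta$ is.

Conditions (a) and (b) of Definition \ref{bh} hold with $x=1/r$. Condition (c) follows from \eqref{inv}, because $\p_U\tau>0$, $\p_V\tau>0$, and $Q/\Delta\to\Xi$ as $r\to\infty$. So Kerr--AdS is an AdS black hole, and
\begin{equation}\label{hkerr}
\Xi\,h(u,u)=\int\Big(\Delta|\p_ru|^2+\Delta_\theta|\p_\theta u|^2+J_2|\p_\varphi u|^2+\big(\nu^2-\tfrac94\big)\rho^2|u|^2\Big)dr\,d\omega .
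\end{equation}

\subsection{Within the Hawking--Reall bound}
The next result is essentially contained in \cite{HR,HW}. We give a short proof of the form we need. It uses the inequality
\begin{equation}\label{hardy}
\int k|u'|^2\geq\int(F'-F^2/k)|u|^2,
\end{equation}
where $k>0$, $F$ is real, and $F|u|^2$ vanishes at the endpoints. This is obtained by expanding $\int k|u'+Fu/k|^2\geq0$.

\begin{proposition}\label{kerr}
If $r_+^2>|a|$, then {\rm(HR)} and {\rm(PE)} hold for all $\nu>0$.
\end{proposition}
\begin{proof}
The polynomial $\Delta-(r^2-r_+^2)^2$ is a convex quadratic which vanishes at $r_+$ with positive slope. So it is positive for $r>r_+$, and
\[
J_2\sin^2\theta\geq\Xi^2A_+^{-2}(r_+^4-a^2)>0.
\]
Thus $-\tilde g^{-1}$ is positive definite on the covectors annihilating $K$, up to $r=\infty$. This is (HR).

For (PE), use $2M=A_+(1+r_+^2)/r_+$ to obtain
\[
r^2\Delta-(rA-r_+A_+)^2=(r-r_+)\Big(\Xi r^3+\frac{r_+^4-a^2}{r_+}\,r^2+(r_+^4-a^4)r+r_+A_+^2\Big)\geq0 .
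\]
So \eqref{hardy} with $k=\Delta$ and $F=\frac32(rA-r_+A_+)$ gives
\[
\int\Delta|\p_ru|^2dr\geq\int\big(\tfrac94r^2+\tfrac32a^2\big)|u|^2dr .
\]
In the variable $y=\cos\theta$, take $k=(1-y^2)\Delta_\theta$ and $F=-\frac32a^2y(1-y^2)$. Since $a^2(1-y^2)\leq\Delta_\theta$, we have $F^2/k\leq\frac94a^2y^2$. Hence
\[
\int\Delta_\theta|\p_\theta u|^2d\omega\geq\int\big(\tfrac94a^2\cos^2\theta-\tfrac32a^2\big)|u|^2d\omega .
\]
The two weights add up to $\frac94\rho^2$. By \eqref{hkerr}, $h(u,u)\geq\nu^2\|u\|^2_{L^2(\mu)}$.
\end{proof}

\subsection{At and beyond the Hawking--Reall bound}

\begin{theorem}\label{nogo}
Suppose $r_+^2\leq|a|$, and let $0<\beta'<\infty$. Then there are no $\beta'$-KMS holographic Hadamard two-point functions on $X^+$.
\end{theorem}
\begin{proof}
Suppose that $\Lambda^\pm$ is such a pair. For $f\in\Hc^{-1,\infty}(X^+)$ write $\Lambda^\pm[f]=(f|\Lambda^\pm f)$, and define the non-negative quadratic forms
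\[
\mathsf M[f]=\int\e^{-\beta'\lambda/2}d\mu_f^+,\qquad\mathsf E[f]=\int\lambda(1-\e^{-\beta'\lambda})\,d\mu^+_f .
\]
With $u=Gf$, the KMS condition and \eqref{green} give
\begin{equation}\label{moments}
q(u,u)=\int(1-\e^{-\beta'\lambda})\,d\mu_f^+,\qquad q(u,D_tu)=\mathsf E[f]\geq0 .
\end{equation}

We apply this to the solution $u\in\cY$ with $u=\psi$ and $Ku=0$ on $\Sigma$. Here $\psi\in\Cc(\Sigma^{+\circ})$ satisfies $\p_\varphi\psi=\ii j\psi$. We have $u=Gf_\delta$, where $f_\delta=[P,\chi(t/\delta)]u$ and $\chi$ is a smooth step function. For small $\delta$, finite speed of propagation gives $f_\delta\in\Cc(X^{+\circ})$. The formula for $q_+$ and \eqref{inv} give
\begin{equation}\label{values}
q(u,D_tu)=h(\psi,\psi),\qquad q(u,u)=-\ii\Gamma(\psi,\psi)=-\frac{2j\Omega}{\Xi}\int J_1|\psi|^2dr\,d\omega .
\end{equation}

\emph{The case $r_+^2<|a|$.} Here $J_2<0$ near the equator for large $r$. Let $\psi=\e^{\ii j\varphi}\psi_0(r,\theta)$ with $\psi_0\neq0$ supported in that region. For large $j$ we get $h(\psi,\psi)<0$, which contradicts \eqref{moments}.

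\emph{The case $r_+^2=|a|$.} Fix a compact neighborhood in $X^+$ of $\{t=0,\ r_++1\leq r\leq\infty\}$, and consider $f$ supported in it. Choose $B_\pm\in\Psb^0$, compactly supported in $X^+$, such that $\WF^\Psi(B_\pm)\cap\dN^\mp=\emptyset$ and $f=B_+f+B_-f$ for all such $f$. By \eqref{had}, the operators $B_\pm^*\Lambda^\mp B_\pm$ are regularizing. So for every $k$,
\[
\mathsf R[f]:=\Lambda^-[B_+f]+\Lambda^+[B_-f]\leq C_k\|f\|^2_{H^{-1,-k}} .
\]
The KMS condition gives $\mathsf M\leq\epsilon\Lambda^\pm+\epsilon^{-1}\Lambda^\mp$ for all $\epsilon>0$. Applying this to $B_\pm f$, we obtain
\[
\mathsf M[f]\leq2\mathsf M[B_+f]+2\mathsf M[B_-f]\leq4\epsilon\big(\Lambda^+[f]+\Lambda^-[f]\big)+C_\epsilon\mathsf R[f].
\]
Comparing integrands gives two further inequalities:
\[
\Lambda^+[f]+\Lambda^-[f]\leq C\big(\mathsf M[f]+\mathsf E[f]\big),\qquad|q(u,u)|\leq\epsilon'\mathsf E[f]+C_{\epsilon'}\mathsf M[f]\quad(\epsilon'>0).
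\]
For small $\epsilon$, the first one lets us absorb $\mathsf M[f]$, so that $\mathsf M[f]\leq C\epsilon\mathsf E[f]+C_\epsilon\mathsf R[f]$. We insert this in the second one. It follows that for all $\epsilon>0$ and all $k$,
\begin{equation}\label{key}
|q(u,u)|\leq\epsilon\,q(u,D_tu)+C_{\epsilon,k}\|f\|^2_{H^{-1,-k}} .
\end{equation}

Now take
\[
\psi=\e^{\ii j\varphi}\psi_0\big(j^{-1/2}r,\,j^{1/2}\cos\theta\big),\qquad0\neq\psi_0\in\Cc\big((1,2)\times(-1,1)\big),
\]
with $j$ large. Then $\int|\psi|^2dr\,d\omega$ does not depend on $j$. Because $r_+^4=a^2$, we have $J_2=O(r^{-2}+\cos^2\theta)=O(j^{-1})$ on $\supp\psi$. So each of the four terms in \eqref{hkerr} is $O(j)$. Moreover $\Omega\neq0$ and $J_1\geq r_+^2$. By \eqref{values},
\[
q(u,D_tu)\leq Cj,\qquad|q(u,u)|\geq cj,\qquad c>0.
\]

For fixed $j$ and $\delta\to0$, the functions $f_\delta$ converge in $H^{-1,-2}$ to $f^{(j)}=P(1_{t>0}u)$. This distribution satisfies $|(f^{(j)}|v)|=|q(u,v)|$ for all test functions $v$. Hence $\|f^{(j)}\|_{H^{-1,-2}}\leq C\|\gamma u\|_\cC$, which grows at most polynomially in $j$.

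The field $\p_\varphi$ is tangent to $\p X$, and $f^{(j)}=(\ii j)^{-l}\p_\varphi^lf^{(j)}$ for all $l$. So $\|f^{(j)}\|_{H^{-1,-k}}$ is bounded in $j$ if $k$ is large. Now \eqref{key} gives $cj\leq\epsilon Cj+C_\epsilon$ for all large $j$. This is false for small $\epsilon$.
\end{proof}

Theorems \ref{main1} and \ref{main2} follow from Proposition \ref{kerr} and Theorems \ref{exist}, \ref{unique}, \ref{therm} and \ref{nogo}.

\subsection{Myers--Perry--AdS black holes}\label{MP}
The five-dimensional metrics of \cite{MW} are
\[
g=\frac{r^4\mathsf f}{r^4+b}\,dt^2-\frac{dr^2}{\mathsf f}-\frac{r^2}4\big(d\theta^2+\sin^2\!\theta\,d\phi^2\big)-\frac{r^4+b}{r^2}\Big(d\psi+\tfrac12\cos\theta\,d\phi-\Omega(r)\,dt\Big)^2,
\]
where
\[
b=2Ma^2,\qquad\mathsf f=1+r^2-\frac{2M-b}{r^2}+\frac{b}{r^4},\qquad\Omega(r)=\frac{2Ma}{r^4+b}.
\]
Let $r_+$ be the largest root of $\mathsf f$, assumed simple, and let $\Omega_+=\Omega(r_+)$. Use the angle $\psi-\Omega_+t$, and define $U,V$ as above with $dr_*=(r^4+b)^{1/2}r^{-2}\mathsf f^{-1}dr$. Then $dU$ and $dV$ are null, and $(\Omega(r)-\Omega_+)dt$ is an analytic multiple of $UdV-VdU$. So we obtain an AdS black hole with $\cB=\mathbb S^3$.

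The equation $\mathsf f(r_+)=0$ gives $\Omega_+^2=b(1+r_+^2)/(r_+^6+br_+^2)$. Hence $|\Omega_+|<1$ if and only if $b<r_+^6$. In that case, for $r>r_+$,
\[
r^6\mathsf f-(r^4-r_+^4)^2=(r^2-r_+^2)\Big(r^4+\frac{r_+^6-b}{r_+^2}\,r^2+r_+^6\Big)>0 .
\]
This implies (HR), because
\[
g(K,K)=\frac{r^6\mathsf f-\Omega_+^2(r^4-r_+^4)^2}{r^2(r^4+b)},
\]
and $r^{-2}g(K,K)\to1-\Omega_+^2$ as $r\to\infty$. It also implies (PE). Indeed, $d\mu$ is proportional to $r^3dr\,d\omega$ and $m^2=\nu^2-4$, while \eqref{hardy} with $k=r^3\mathsf f$ and $F=2(r^4-r_+^4)$ gives
\[
\int r^3\mathsf f\,|\p_ru|^2dr\geq4\int r^3|u|^2dr .
\]
So Theorems \ref{exist}, \ref{unique} and \ref{therm} apply whenever $|\Omega_+|<1$ and $\nu>0$. In particular, the Hartle--Hawking state conjectured in \cite{MW} exists.

\appendix
\section{Wick rotation and positive frequency}\label{app}

Boundary values of Euclidean solutions are Cauchy data of positive frequency. Statements of this kind are proved in \cite{GW,Ge} by means of Calder\'on projectors. We give a direct proof of the local version used above. The notation is that of Section \ref{s4}. Distributional solutions have Cauchy data on $\Sigma^\circ$ because $\Sigma$ is non-characteristic.

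\begin{lemma}\label{local}
Let $u$ be a distribution with $Pu=0$ in $X^\circ$. Suppose that
\[
|q(\overline{\gE\psi},\gamma u)|\leq C\|\PE\psi\|_{L^2(\DD)}
\]
for all test functions $\psi$ on $\DD$. Then $\WF(u)\subset\dN^+$ over $\cB$.
\end{lemma}
\begin{proof}
We work in a small chart $(T,y)$ centered at a point of $\cB$. Let $\chi(y)$ be a cutoff equal to $1$ near $0$. Geometrical optics \cite{La} provides functions
\[
v_\eta=\e^{\ii\Phi(T,y,\eta)}a(T,y,\eta),\qquad|\eta|\geq1,
\]
with the following properties.
\begin{itemize}
\item The phase is real and homogeneous of degree one in $\eta$. It satisfies $\Phi(0,y,\eta)=y\cdot\eta$ and $d_{T,y}\Phi\in\dN^+$.
\item The amplitude $a\in S^0$ is compactly supported in $y$ and equals $\chi$ at $T=0$. Its $T$-derivatives at $T=0$ are supported in $\supp\chi$.
\item The remainder $\e^{-\ii\Phi}Pv_\eta$ belongs to $S^{-\infty}$.
\end{itemize}
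By \eqref{atB}, $\p_T\Phi\geq2c|\eta|$ with $c>0$ if the chart is small.

\emph{Step 1: $q(\bar v_\eta,u)=O(|\eta|^{-\infty})$.} Let $\Phi_l$ and $a_l$ be the Taylor polynomials in $T$ of degree $l$ of $\Phi$ and $a$. The function $\e^{-\ii\Phi_l}P(\e^{\ii\Phi_l}a_l)$ is holomorphic in $T$ and is $O(|\eta|^2)$. Its Taylor coefficients of order at most $l-2$ are those of $\e^{-\ii\Phi}Pv_\eta$. So for small complex $T$ it is
\[
O\big(|T|^{l-1}|\eta|^2+|\eta|^{-l}\big).
\]
For $T=\ii s$ with $s\geq0$ small, we have $|\e^{\ii\Phi_l}|\leq\e^{-cs|\eta|}$. Let $\psi$ be $\e^{\ii\Phi_l}a_l$ evaluated at $T=\ii s$ and multiplied by a cutoff in $s$ which equals $1$ near $0$. Then $\gE\psi=\gamma v_\eta$ and $\|\PE\psi\|_{L^2}=O(|\eta|^{3-l})$. Since $l$ is arbitrary, the hypothesis gives the claim.

\emph{Step 2: a comparison solution.} Repeat the construction of $v_\eta$ with a cutoff equal to $1$ near $\supp\chi$. Integrate the result against the Fourier transform of a localization of $u|_{T=0}$. This gives a distribution $u'$ such that $Pu'$ is smooth, $\WF(u')\subset\dN^+$, and $(u-u')|_{T=0}$ is smooth near $\supp\chi$.

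We claim that $q(\bar v_\eta,u')=O(|\eta|^{-\infty})$ as well. Let $\vartheta(T)$ pass from $0$ to $1$ in a short interval around $0$. By Green's formula, $q(\bar v_\eta,u')$ is a constant multiple of $\int u'\,[P,\vartheta]v_\eta\,d\mathrm{vol}_g$, up to integrals of $v_\eta Pu'$ and $u'Pv_\eta$ against $\vartheta-1_{T>0}$.

The last two integrals decrease rapidly. For the first of them this is because $Pu'$ is smooth and $d_y\Phi\neq0$. For the second it is because $Pv_\eta$ decreases rapidly in $C^\infty$. The main term is the pairing of $u'$ with $\e^{\ii\Phi}$ times a compactly supported symbol. It decreases rapidly because $-d\Phi\in\dN^-$ does not meet $\WF(u')$.

\emph{Step 3: conclusion.} We now know that $q(\bar v_\eta,u-u')=O(|\eta|^{-\infty})$. The term that contains $(u-u')|_{T=0}$ decreases rapidly, since this function is smooth near $\supp\chi$. The other term is a constant multiple of the Fourier transform of $\chi\,\p_n(u-u')\,d\sigma$ at $-\eta$.

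Hence both Cauchy data of $u-u'$ are smooth near $0$. As $P(u-u')$ is smooth, $u-u'$ is smooth near the chosen point of $\cB$. So $\WF(u)=\WF(u')\subset\dN^+$ there.
\end{proof}

\end{document}
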